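\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}

\title{One-cusped manifolds, trace fields and modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer the question, raised by Long and Reid, of which imaginary quadratic fields are invariant trace fields of one-cusped hyperbolic $3$-manifolds: all of them are. By a theorem of Chinburg, Long and Reid, only finitely many arise from arithmetic manifolds. More generally, we show that every non-real multiquadratic field is both the invariant trace field and the cusp field of a one-cusped manifold. The examples are obtained by cutting finite covers of Bianchi orbifolds along totally geodesic surfaces and regluing the pieces so that all of the cusps merge.
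\end{abstract}

\section{Introduction}

The invariant trace field of an orientable, finite volume hyperbolic $3$-manifold $\HH^3/\Gamma$ is the subfield of $\mathbb C$ generated by the numbers $\mathrm{tr}(\gamma)^2/\det(\gamma)$, for $\gamma\in\Gamma\leq PGL_2(\mathbb C)$. It is a non-real number field, it depends only on the commensurability class, and it contains the shape of each cusp \cite[\S 2]{NR}. The subfield generated by these shapes is the {\it cusp field}. Neumann has conjectured that every non-real number field is an invariant trace field \cite{Ne}.

Our subject is the realization problem for manifolds with exactly one cusp, that is, for complements of hyperbolic knots in closed $3$-manifolds. The restriction matters even for an imaginary quadratic field $k$. The Bianchi group $PSL_2(\cO_k)$ has invariant trace field $k$, but its number of cusps is the class number of $k$. Chinburg, Long and Reid \cite{CLR} proved that this cannot in general be repaired by passing to a commensurable group: only finitely many arithmetic commensurability classes contain a one-cusped orbifold. (See \cite{BR} for further restrictions on one-cusped arithmetic manifolds.) A cusped manifold with a quadratic invariant trace field and integral traces is arithmetic \cite[Theorem 8.3.2]{MR}, so any other example must have non-integral traces. This leads to the following question of Long and Reid \cite{LR}.

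\begin{question}\label{q:LR}
Which imaginary quadratic fields are invariant trace fields of one-cusped hyperbolic $3$-manifolds?
\end{question}

As far as we know, only finitely many such fields appear in the literature. We show that every one occurs, as does every compositum of them. A number field is {\it multiquadratic} if it is generated by square roots of rational numbers; quadratic fields are included.

\begin{theorem}\label{t:main}
Let $K\subset\mathbb C$ be a non-real multiquadratic field and let $S$ be a finite set of rational primes. There is an orientable, finite volume hyperbolic $3$-manifold with exactly one cusp whose invariant trace field and cusp field are both equal to $K$, and whose traces are integral at all primes over $S$.
\end{theorem}

When $K=k$ is quadratic the fundamental groups are lattices contained in $PGL_2(k)$. Thus the finiteness theorem of \cite{CLR} does not extend to quasi-arithmetic manifolds. The freedom in the choice of $S$ has the following consequence.

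\begin{corollary}\label{c:classes}
For all but finitely many imaginary quadratic fields $k$, there are infinitely many pairwise incommensurable one-cusped hyperbolic $3$-manifolds with invariant trace field $k$.
\end{corollary}

Without a restriction on the number of cusps, multiquadratic fields are realized by gluing arithmetic manifolds along thrice-punctured spheres \cite[\S 5.6]{MR}, a version of the construction of Gromov and Piatetski-Shapiro \cite{GPS}. Chesebro and DeBlois \cite{CD} glued along four-punctured spheres to obtain link complements with trace field $\Q(i,\sqrt2)$, and observed that regluing can produce non-integral traces. Kolpakov and Martelli \cite{KM} used cut-and-paste operations to control the number of cusps of hyperbolic $4$-manifolds. In our setting the difficulty is to find disjoint surfaces which reach every cusp, and then to give them enough symmetries.

Here are the pieces we use. A {\it modular surface} is a connected hyperbolic surface together with a finite, locally isometric orbifold covering of $\HH^2/PSL_2(\Z)$. The {\it width} of one of its cusps is the degree of the covering there. An isometry between modular surfaces is {\it modular} if it is induced by an element of $PGL_2(\Z)\leq\mathrm{Isom}(\HH^2)$. A {\it block} is a connected, orientable, complete, finite volume hyperbolic $3$-manifold with non-empty totally geodesic boundary such that
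\begin{itemize}
\item each boundary component is given the structure of a modular surface;
\item each cusp cross section is an annulus, and the two cusps of the boundary which it joins have the same width.
\end{itemize}
Every Bianchi orbifold has a finite cover which can be cut into blocks (Proposition \ref{p:cut}). Theorem \ref{t:main} follows from this and the next result.

\begin{theorem}\label{t:assemble}
Let $X_1,\dots,X_r$ be blocks. There are finite covers $X_j'\to X_j$ and an orientable, finite volume, one-cusped hyperbolic $3$-manifold obtained from copies of the $X_j'$, at least one of each, by pairing their boundary components with modular isometries.
\end{theorem}

The construction gives no control on homology, and in particular it does not produce knots in $S^3$. There the figure-eight is the only arithmetic example \cite{Re}, and we leave the following question open.

\begin{question}
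Is the figure-eight the only hyperbolic knot in $S^3$ whose trace field is quadratic?
\end{question}

In section \ref{s:planes} we find, for each Bianchi group, an invariant family of planes which passes through every cusp in a single direction (Proposition \ref{p:system}). In section \ref{s:cut} we select disjoint surfaces from this family in a finite cover, and deduce Theorem \ref{t:main} and Corollary \ref{c:classes} from Theorem \ref{t:assemble}. In section \ref{s:sym} we pass to covers of the blocks whose boundary components are all copies of one highly symmetric surface (Proposition \ref{p:sym}). Theorem \ref{t:assemble} is proved in section \ref{s:merge}.

\section{Bianchi groups and modular planes}\label{s:planes}

In this section $k$ is an imaginary quadratic field with ring of integers $\cO$, and $\Gamma$ is a finite index subgroup of $PSL_2(\cO)$. Its parabolic fixed points are the points of $\PP^1(k)$, and it is commensurated by $PGL_2(k)$. We refer to \cite{MR} for background. Stabilizers are denoted by subscripts.

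Let $P_0$ be the vertical plane over $\R$ in the upper half-space, co-oriented towards $\mathrm{Im}\,z>0$, and let $\tau(z)=z+1$. A {\it modular plane} is a coset $g\,PSL_2(\Z)$ with $g\in PGL_2(k)$, and the elements of the coset are its {\it frames}. It determines a co-oriented plane $P=gP_0$, by which we usually denote it, and a group $G_P=g\,PSL_2(\Z)g^{-1}$ in which $\Gamma_P=\Gamma\cap G_P$ has finite index. If $x$ belongs to $\partial P\cap\PP^1(k)=g\PP^1(\Q)$, we say that $P$ {\it passes through} $x$. In this case we choose a frame with $g\infty=x$ and set $u_{P,x}=g\tau g^{-1}$. This parabolic does not depend on the choice.

\begin{definition}
A {\bf modular system} for $\Gamma$ is a set $\cP$ of modular planes, consisting of finitely many $\Gamma$-orbits, such that\\
$(1)$ distinct members have distinct underlying planes;\\
$(2)$ some member passes through each $x\in\PP^1(k)$;\\
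$(3)$ the parabolic $u_x=u_{P,x}$ is the same for all members $P$ through $x$.
\end{definition}

By (1) and (3), the members through a point $x$ are parallel, disjoint and coherently co-oriented. Other pairs of members may cross. A modular system for $\Gamma$ is also one for each finite index subgroup.

For a number field $K$, let $G_S(K)$ be the group of elements of $PGL_2(K)$ which lie in $PGL_2(\cO_{K,\mathfrak l})$ for every prime $\mathfrak l$ over $S$.

\begin{proposition}\label{p:system}
For any finite set $S$ of rational primes, some torsion-free finite index subgroup of $PSL_2(\cO)$ has a modular system whose frames lie in $G_S(k)$.
\end{proposition}

\begin{proof}
By Selberg's lemma we can ignore the requirement that the subgroup be torsion-free.

First suppose that $\cO^*=\{\pm1\}$ and take $\Gamma=PSL_2(\cO)$. Each $\Gamma_x$ is a group of parabolics. The $\Gamma$-orbits in $\PP^1(k)$ correspond to ideal classes, a line $\ell\subset k^2$ being sent to the class of the module $\ell\cap\cO^2$. We construct one plane for each unordered pair $\{C,C^{-1}\}$ of classes.

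Choose an ideal $\mathfrak b\in C$. If $C^2=1$, let $\mathfrak a=\cO$. Otherwise let $\mathfrak a$ be an ideal of prime norm $p\notin S$ in the class $C^{-2}$; there are infinitely many. Since $\mathfrak b^2\mathfrak a$ is principal, Steinitz's theorem gives a basis $e_1,e_2$ of $k^2$ with
$$\cO^2=\mathfrak b\,e_1\oplus\mathfrak{ba}\,e_2.$$
Let $g$ be the matrix with columns $e_1,e_2$ and let $P$ be the modular plane it frames. At each prime over $S$ the lattices $g\cO^2$ and $\cO^2$ are homothetic, so $g\in G_S(k)$. Further,
$$g^{-1}SL_2(\cO)g=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(k): a,d\in\cO,\ b\in\mathfrak a^{-1},\ c\in\mathfrak a\right\}.$$
If $C^2=1$, then $g^{-1}\Gamma_Pg=PSL_2(\Z)$ and its one cusp has class $C$. Otherwise $g^{-1}\Gamma_Pg=\Gamma_0(p)$ and its two cusps have the distinct classes $C$ and $C^{-1}$.

Let $\cP$ be the union of the orbits of these planes. The cusps of the chosen surfaces $P/\Gamma_P$ correspond bijectively to those of $\HH^3/\Gamma$. Hence the members of $\cP$ through any $x\in\PP^1(k)$ form exactly one $\Gamma_x$-orbit. This proves (2), and also (3) since $\Gamma_x$ commutes with $u_{P,x}$. A member with the same underlying plane as $P$ is therefore the image of $P$ under an element of $\Gamma$ which, in the frame $g$, is a translation by some $b\in\mathfrak a^{-1}\cap\R=\Z$. This proves (1).

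Next suppose that $k$ is $\Q(i)$ or $\Q(\omega)$, where $\omega=e^{2\pi i/3}$, and let $\Gamma$ be the principal congruence subgroup of level $2$. Again each $\Gamma_x$ is a group of parabolics. Since $\cO$ is principal and $\cO^*$ maps onto $(\cO/2)^*$, the cusps of $\HH^3/\Gamma$ correspond to the points of $\PP^1(\cO/2)$. If $P$ has a frame $g\in PGL_2(\cO)$, then $P/\Gamma_P$ has the three cusps $g\infty,g0,g1$. Let $\cP$ consist of the orbits of $P_0$ and $gP_0$, where
$$g=\begin{pmatrix}i&1-i\\1&-i\end{pmatrix}\qquad\hbox{or}\qquad g=\begin{pmatrix}1&\omega\\0&1\end{pmatrix}$$
respectively. In the first case the cusps $\infty,0,1,i,1+i,1/(1-i)$ represent the six points of $\PP^1(\cO/2)$ once each, and we conclude as before using $2\cO\cap\R\subset\Z$. In the second case $0,1,\omega,1+\omega$ occur once and $\infty$ occurs twice. The members through $\infty$ are framed by translations by elements of $\cO$, so (3) holds there too. So does (1), because each member has a $\Gamma$-translate through $\infty$.
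\end{proof}

\begin{lemma}\label{l:finite}
Let $\cP$ be a modular system for a torsion-free group $\Gamma$. Then $\cP$ is locally finite, and there is a $\Gamma$-invariant family of disjoint horoballs $B_x$, $x\in\PP^1(k)$, such that $B_x$ meets only the members through $x$. The members which meet a given $P\in\cP$ fall into finitely many $\Gamma_P$-orbits.
\end{lemma}

\begin{proof}
Start with any invariant family of disjoint open horoballs. The complement in $P$ of the horoballs centered on $\partial P$ is compact modulo $\Gamma_P$. Thus $P/\Gamma_P\to\HH^3/\Gamma$ is proper, and local finiteness follows. Shrink the horoballs so that they miss the images of these finitely many compact sets. Since the members through $x$ are disjoint, distinct members now meet only outside the horoballs. The last assertion follows from cocompactness and local finiteness.
\end{proof}

\section{Disjoint surfaces through every cusp}\label{s:cut}

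This section constructs blocks and reduces Theorem \ref{t:main} to Theorem \ref{t:assemble}. Fix a torsion-free group $\Gamma$ with a modular system $\cP$.

We use the following theorem of Minasyan and Mineh \cite{MM}: in a finitely generated Kleinian group, any product $H_1H_2\cdots H_n$ of finitely generated subgroups is closed in the profinite topology. The next lemma is an elementary relative of the trivial wall projections of Haglund and Wise \cite{HW}.

\begin{lemma}\label{l:class}
For each $x\in\PP^1(k)$ there are a finite index subgroup $\Gamma'\leq\Gamma$ and a homomorphism $\phi:\Gamma'\to\Z$ such that\\
$(1)$ $P/\Gamma'_P$ embeds in $\HH^3/\Gamma'$ for every $P\in\cP$;\\
$(2)$ $\phi$ vanishes on $\Gamma'_P$ for every $P\in\cP$, and does not vanish on $\Gamma'_x$.
\end{lemma}

\begin{proof}
Place $x$ at infinity. The members through $x$ are parallel vertical planes, and by Lemma \ref{l:finite} the others are hemispheres of bounded radius. As $\Gamma_x$ has rank two, we can choose members $A,B$ through $x$ so far apart that no member meets both. Let $\mathcal A$ and $\mathcal B$ be the sets of members which meet $A$ and $B$ respectively, so that $A\in\mathcal A$, $B\in\mathcal B$ and $\mathcal A\cap\mathcal B=\emptyset$.

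By Lemma \ref{l:finite}, the set $\{\gamma\in\Gamma:\gamma\mathcal A\cap\mathcal B\neq\emptyset\}$ is a finite union of sets of the form $\Gamma_B\,\gamma\,\Gamma_P\,\Gamma_A$. Similarly, for each $P$ in a set of orbit representatives, $\{\gamma\in\Gamma:\gamma P\ne P,\ \gamma P\cap P\neq\emptyset\}$ is a finite union of double cosets $\Gamma_P\gamma\Gamma_P$. All of these sets are profinitely closed and none contains the identity. Choose a finite index normal subgroup $\Gamma_1$ which avoids them. In $\HH^3/\Gamma_1$ each member $P$ projects to a properly embedded co-oriented surface $F_P$, and no $F_P$ meets both $F_A$ and $F_B$. In particular $F_A\cap F_B=\emptyset$.

Recording signed crossings with $F_A$ and $F_B$ defines a homomorphism from $\Gamma_1$ to the free group $\langle a,b\rangle$. It sends each $\pi_1(F_P)$ into a conjugate of $\langle a\rangle$ or $\langle b\rangle$. Let $\lambda\in\Gamma_1\cap\Gamma_x$ be a translation which does not preserve $A$. A straight loop representing $\lambda$ in a small cusp torus crosses both $F_A$ and $F_B$, always with the same sign. So the image of $\lambda$ has non-zero exponent sums $m$ and $n$.

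Fix $q>|m|,|n|$ and pass to the quotient $\Z/q*\Z/q$. Each $\pi_1(F_P)$ now has finite image. The image of $\lambda$ is not conjugate into a factor, as one sees by abelianizing, so it has infinite order. By M. Hall's theorem, a power of it belongs to a basis of a finite index free subgroup $L$ of $\Z/q*\Z/q$. Let $\Gamma'$ be the preimage of $L$, and let $\phi$ be the exponent sum of that basis element.
\end{proof}

\begin{proposition}\label{p:cut}
Some finite cover $M'$ of $\HH^3/\Gamma$ contains disjoint embedded surfaces, each the image of a member of $\cP$, whose union enters every cusp of $M'$. Each component of the result of cutting $M'$ along these surfaces is a block.
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:class} to a representative of each cusp of $\HH^3/\Gamma$, and let $\Gamma_2$ be a finite index normal subgroup of $\Gamma$ contained in all of the resulting groups. The members of $\cP$ project to finitely many embedded surfaces $F_1,\dots,F_s$ in $M_2=\HH^3/\Gamma_2$.

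Let $U\subset H^1(M_2;\Q)$ be the space of classes which vanish on every $F_i$. It is invariant under $\Gamma/\Gamma_2$. Hence, by Lemma \ref{l:class}, the classes in $U$ which vanish on any given cusp of $M_2$ form a proper subspace. So there is an integral class $\phi\in U$ which is non-zero on every cusp.

For $i\neq j$ the intersection $F_i\cap F_j$ is a compact $1$-manifold by Lemma \ref{l:finite}. Let $n_{ij}$ be its number of components. Choose a prime $p>\sum_{i<j}n_{ij}$ such that $\phi$ is non-zero modulo $p$ on every cusp, and let $M'\to M_2$ be the corresponding cyclic cover of degree $p$. Each cusp has connected preimage, while each $F_i$ has $p$ disjoint homeomorphic lifts. A given lift of $F_i$ meets at most $n_{ij}$ lifts of $F_j$. We can therefore choose successively one lift of each $F_j$, disjoint from those already chosen. The union of these lifts enters every cusp of $M'$.

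The chosen surfaces are two-sided, and they cut each cusp torus into annuli. Write $M'=\HH^3/\Gamma'$. A boundary component $P/\Gamma'_P$ is made modular by its covering of $P/G_P$. The width of its cusp at $x$ is the least $w>0$ with $u_x^w\in\Gamma'$, which does not depend on $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} modulo Theorem \ref{t:assemble}]
Since $K$ is not real, it is generated by imaginary quadratic fields $k_j=\Q(\sqrt{-d_j})$, $1\leq j\leq r$. For each $j$, Propositions \ref{p:system} and \ref{p:cut} provide a block $X_j$ whose holonomy and boundary frames lie in $G_S(k_j)$. Let $M$ be the one-cusped manifold given by Theorem \ref{t:assemble}.

Let $\sigma$ be the reflection in $P_0$. It acts by complex conjugation and so normalizes $G_S(K)$. When written in frames, a modular isometry is the restriction to $P_0$ of some $h\in PGL_2(\Z)$, and its two extensions to $\HH^3$ are $h$ and $h\sigma$. Thus $M$ has an atlas with transition maps in $G_S(K)\rtimes\langle\sigma\rangle$. As $M$ is orientable, its holonomy lies in $G_S(K)$. Hence its invariant trace field is contained in $K$ and its traces are integral over $S$.

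It remains to show that the cusp shape generates $K$. Let $P,P'$ be the two planes bounding a lift, centered at $x$, of a cusp of $X_j'$. Take frames $g,g'$ for them which send $\infty$ to $x$. Since $u_{P,x}=u_{P',x}$, the element $g^{-1}g'$ is a translation by a non-real element of $k_j$. So in the frame $g$, the sets $g\Z$ and $g'\Z$ appear as two cosets of $\Z$ which differ by such an element.

Now develop the cusp of $M$ at $\infty$, starting with one of these frames. Elements of $PGL_2(\Z)$ which fix $\infty$ preserve $\Z$, and each $k_j$ is invariant under negation and conjugation. Hence the successive gluing surfaces appear as horizontal lines carrying cosets $w_m+\Z$, where $\mathrm{Im}\,w_m$ is increasing and $w_{m+1}-w_m\in k_j$ if the intervening strip comes from $X_j'$. The peripheral group preserves this pattern. It is generated by an integer translation and a translation by $w_L-w_0$ plus an integer, where $L$ is the total number of annuli. Every $X_j'$ contributes an annulus, so the cusp shape is
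$$q_0+q_1\sqrt{-d_1}+\dots+q_r\sqrt{-d_r},\qquad q_j\in\Q,\quad q_1,\dots,q_r>0,$$
where the square roots lie in the upper half-plane. A non-trivial automorphism of $K$ changes the signs of some of the $\sqrt{-d_j}$, and so decreases the imaginary part of this number. Therefore the cusp shape generates $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:classes}]
For a finite volume hyperbolic $3$-manifold $M$, let $D(M)$ be the set of rational primes over which some trace is not integral. It is finite because $\pi_1(M)$ is finitely generated. It is a commensurability invariant because $\mathrm{tr}(\gamma^n)$, $n\geq 1$, is integral at a prime exactly when $\mathrm{tr}(\gamma)$ is.

By \cite{CLR}, for all but finitely many $k$ no one-cusped manifold $M$ with invariant trace field $k$ is arithmetic, so that $D(M)\neq\emptyset$. Given such manifolds $M_1,\dots,M_n$, Theorem \ref{t:main} with $S=\bigcup D(M_i)$ produces another which is commensurable with none of them.
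\end{proof}

\section{Blocks with symmetric boundary}\label{s:sym}

Our aim in this section is to construct the covers $X_j'$. The {\it cusp graph} of a block has a vertex for each boundary component and an edge for each annular cusp. A graph is {\it simple} if it has no loops and no multiple edges.

We need Wise's malnormal special quotient theorem \cite{Wi} (see also \cite{AGM}), which we state together with the injectivity assertion of Osin's Dehn filling theorem \cite[Theorem 1.1]{Os}. Its use to prescribe covers of boundary surfaces is modeled on \cite{Wi} and \cite{Ag}.

\begin{theorem}[Wise, Osin]\label{t:msqt}
Let $\Pi$ be a word-hyperbolic, virtually compact special group and let $H_1,\dots,H_n$ be an almost malnormal collection of quasiconvex subgroups. There are finite index subgroups $\dot H_i\leq H_i$ with the following property. If $R_i$ is a finite index normal subgroup of $H_i$ contained in $\dot H_i$ for each $i$, then $\Pi/\langle\!\langle R_1,\dots,R_n\rangle\!\rangle$ is virtually special, hence residually finite, and each $H_i/R_i$ injects into it.
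\end{theorem}

\begin{proposition}\label{p:sym}
Let $X_1,\dots,X_r$ be blocks. There are a torsion-free finite index subgroup $\Lambda\leq PSL_2(\Z)$, normal in $PGL_2(\Z)$, and finite covers $X_j'\to X_j$ such that\\
$(1)$ each boundary component of each $X_j'$ is the modular surface $\HH^2/\Lambda$;\\
$(2)$ the cusp graph of each $X_j'$ is simple.
\end{proposition}

\begin{proof}
Let $N$ be a large common multiple of all the widths. Truncate the cusps of $X_j$, and to each annulus of width $w$ attach a $2$-handle whose cocore is a singular arc of order $N/w$. Call the resulting compact orbifold $Y_j$. Its double is an orbifold Dehn filling of the double of $X_j$, and so is hyperbolic when $N$ is large \cite{Th}. Thus $Y_j$, with its boundary mirrored, is the quotient of a closed hyperbolic manifold by a smooth action of a finite group. Such an action is conjugate to an isometric one \cite[Theorem H]{DL}. Hence $Y_j$ has a hyperbolic structure with totally geodesic boundary. The singular arcs are geodesics orthogonal to the boundary.

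The group $\Pi_j=\pi_1^{\rm orb}(Y_j)$ is a convex cocompact Kleinian group, so it is word-hyperbolic and virtually compact special \cite{Wi, Ag}. Its boundary subgroups $H_{ji}$ are quasiconvex. They form an almost malnormal collection, since an element of infinite order which preserved two boundary planes of the universal cover would have its axis in both.

Set $\Delta=PSL_2(\Z)/\langle\!\langle\tau^N\rangle\!\rangle$ and $\Delta^*=PGL_2(\Z)/\langle\!\langle\tau^N\rangle\!\rangle$. These are the rotation and reflection groups of the $(2,3,N)$ triangle. By the choice of cone orders, the covering of the modular orbifold by a component of $\partial X_j$ extends to an orbifold covering of $S^2(2,3,N)$ by the corresponding component of $\partial Y_j$. This identifies each $H_{ji}$ with a finite index subgroup of $\Delta$.

Fix $\epsilon>0$ such that each $\partial Y_j$ has a collar of width $\epsilon$, with metric $dt^2+\cosh^2(t)\,g_\partial$. Fix also a smooth, convex, increasing function $f:[t_0,\epsilon]\to\R$ which equals $\cosh t$ near $\epsilon$ and $\delta(t-t_0)$ near $t_0$, for some $t_0<0$ and $\delta>0$. As $\Delta^*$ is residually finite, it has a torsion-free finite index normal subgroup $R$ such that
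\begin{itemize}
\item $R$ lies in each of the subgroups $\dot H_{ji}$ given by Theorem \ref{t:msqt};
\item the cover corresponding to $R$ of each component of each $\partial Y_j$ has injectivity radius greater than $\pi/\delta$ in the metric $g_\partial$.
\end{itemize}
Let $\Lambda$ be the preimage of $R$ in $PSL_2(\Z)$.

From now on we fix $j$ and drop it from the notation. Let $W$ be the normal closure in $\Pi$ of the copies of $R$ in the $H_i$. By Theorem \ref{t:msqt} there is a finite index normal subgroup $\Pi_1\supset W$ of $\Pi$ with $\Pi_1\cap H_i=R$ for all $i$. Every singular arc reaches the boundary, so every torsion element of $\Pi$ is conjugate into some $H_i$. Hence the cover $\widetilde Y$ corresponding to $\Pi_1$ is a manifold. Let $Z$ be obtained from $\widetilde Y$ by coning off each boundary component. Then $\pi_1(Z)=\Pi_1/W$, which is residually finite.

We give $Z$ a non-positively curved metric, following Mosher and Sageev \cite{MS}. Replace each collar by the cone with metric $dt^2+f(t)^2g_\partial$, $t_0\leq t\leq\epsilon$. Away from the cone point, its sectional curvatures lie between $-f''/f$ and $-(1+f'^2)/f^2$, so they are non-positive. Near the cone point it is the Euclidean cone on a closed negatively curved surface of injectivity radius greater than $\pi$. Such a surface is CAT(1), so the cone is CAT(0) \cite[II.4.16, II.3.14]{BH}. Thus the universal cover of $Z$ is CAT(0).

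Extend the lifts to $\widetilde Y$ of the singular arcs radially to the cone points. They form a finite graph in $Z$ whose edges are local geodesics. Local geodesics in a CAT(0) space are embedded and determined by their endpoints, so the preimage of this graph in the universal cover is simple. In other words, the finitely many closed, non-backtracking edge paths of length one or two are essential in $Z$. By residual finiteness there is a finite regular cover $Z'\to Z$ to which none of them lifts as a closed path. The graph in $Z'$ is simple.

Delete the cones from $Z'$, together with the preimages of the $2$-handles. What remains is a finite cover of the truncated block, and determines a finite cover $X'\to X$ whose cusp graph is the graph in $Z'$. This gives (2). Since $Z'\to Z$ is trivial over the cones, each boundary component of $X'$ is the cover of the modular orbifold corresponding to $\Lambda$. This gives (1).
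\end{proof}

\section{Merging the cusps}\label{s:merge}

We now prove Theorem \ref{t:assemble}. Let $X$ be the disjoint union of the blocks $X_j'$ of Proposition \ref{p:sym}. Orient it, and let $\overline X$ be the same manifold with the opposite orientation. Let $V$ and $E$ be the vertex and edge sets of its cusp graph, and let $\Sigma_v$ be the boundary component corresponding to $v\in V$. We identify the cusps of $\Sigma_v$ with the edges at $v$.

The group $PGL_2(\Z)$ normalizes $\Lambda$, acts transitively on $\PP^1(\Q)$, and contains a reflection fixing $\infty$. Hence:
\begin{itemize}
\item[$(*)$] for any edges $e$ at $v$ and $f$ at $w$, there are modular isometries $\psi^+,\psi^-:\Sigma_v\to\Sigma_w$ taking $e$ to $f$, which respectively preserve and reverse the orientation of $\partial X$.
\end{itemize}

We begin with a manifold that has one cusp for each edge. Orient the edges. Let $p$ be a prime and choose $c\in(\Z/p)^V$ so that $\delta_e=c_w-c_v$ is non-zero for each edge $e$ from $v$ to $w$. Take copies $X(t)$ of $X$ and $\overline X(t)$ of $\overline X$ for $t\in\Z/p$. Glue $\Sigma_v\subset X(t)$ to $\Sigma_v\subset\overline X(t+c_v)$ by the identity, and call the resulting surface the {\it wall} $(v,t)$.

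The annulus $e$ in $X(t)$ runs from the wall $(v,t)$ to the wall $(w,t)$. It is followed by the annulus $e$ in $\overline X(t+c_w)$, which ends on the wall $(v,t+\delta_e)$. Thus the $2p$ copies of this annulus form a single torus. Collapsing each annulus to an interval turns the torus into a circle $C_e$, which crosses each wall $(v,t)$ and each wall $(w,t)$ exactly once. Walls with distinct values of $t$ are met in the cyclic order of the residues $t\delta_e^{-1}$.

The next lemma shows that these cyclic orders can be prescribed independently for different edges. It is here that the simplicity of the graph is used.

\begin{lemma}\label{l:orders}
Let $T$ be a finite set of {\em marks}, each mark $m$ being assigned a vertex $v(m)$. For each edge $e$, fix a cyclic order on the marks assigned to the endpoints of $e$. Then there are $p$, $c$ and distinct residues $t_m$ such that every $C_e$ meets the walls $(v(m),t_m)$ in the given order.
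\end{lemma}

\begin{proof}
As the graph is simple, the $\delta_e$ are non-zero and pairwise non-proportional linear forms in the variables $c_v$. So for each non-zero $h\in\Z^E$, the integer polynomial
$$Q_h=\sum_e h_e\prod_{f\neq e}\delta_f$$
is non-zero: restrict it to a hyperplane $\delta_e=0$ with $h_e\neq0$. Given $H$, it follows that for all large $p$ there is a $c\in(\Z/p)^V$ at which every $\delta_e$, and every $Q_h$ with $0<\|h\|\leq H$, is non-zero. For these $h$ we have $\sum h_e\delta_e^{-1}\neq0$ in $\Z/p$. Hence the $h$-th Fourier coefficient of the uniform measure on the finite subgroup
$$\{(t\delta_e^{-1}/p)_{e\in E}:t\in\Z/p\}\subset(\R/\Z)^E$$
vanishes. By Weyl's criterion these subgroups equidistribute as $H\to\infty$.

Choose points $y_m\in(\R/\Z)^E$, $m\in T$, whose $e$-coordinates are distinct and realize the given cyclic order for each $e$. For $H$ large, each $y_m$ can be approximated by a point of the subgroup closely enough to preserve these properties. The parameters of these points are the required $t_m$.
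\end{proof}

Next we describe the regluing. Let $m$ and $n$ be distinct marked walls at the vertices $v$ and $w$, where possibly $v=w$, and let $\psi:\Sigma_v\to\Sigma_w$ be a modular isometry. Cut along both walls, each of which has an $X$-side and an $\overline X$-side. If $\psi$ preserves orientation, use it to glue each side of $m$ to the side of $n$ of the opposite type. If it reverses orientation, use it to glue each side of $m$ to the side of $n$ of the same type. In both cases the result is oriented. We call this {\it cross-gluing $m$ and $n$ by $\psi$}.

When discussing a mark at $v$, we direct each circle $C_e$, for $e$ an edge at $v$, so that it crosses the walls $(v,t)$ from $X$ to $\overline X$. Cross-gluing cuts $C_e$ at $m$ and $C_{\psi e}$ at $n$, for every edge $e$ at $v$. If $\psi$ preserves orientation, it joins the incoming end at each of these points to the outgoing end at the other. If $\psi$ reverses orientation, it joins incoming to incoming and outgoing to outgoing.

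Suppose that two pairs $m,n$ and $m',n'$ are cross-glued by the same $\psi$. Suppose also that, among the marks, $m'$ immediately follows $m$ on $C_e$, and that on $C_{\psi e}$ the mark $n'$ immediately follows $n$ if $\psi$ preserves orientation, and immediately precedes it otherwise. Then the two reconnections between $C_e$ and $C_{\psi e}$ simply exchange two arcs which contain no marks. We call such a pair of reconnections {\it neutral}. Undoing it does not change the number of circles.

\begin{proof}[Proof of Theorem \ref{t:assemble}]
Fix an edge $e_0$ and an endpoint $v$ of it. For each edge $f\neq e_0$, choose an endpoint $w$ of $f$ and isometries $\psi^\pm:\Sigma_v\to\Sigma_w$ taking $e_0$ to $f$, as in $(*)$. For each such $f$ introduce eight new marks, $m_1,\dots,m_4$ at $v$ and $n_1,\dots,n_4$ at $w$. By Lemma \ref{l:orders} we can arrange that each of these groups of four is consecutive on every circle which meets it, in the following order:
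$$\begin{array}{ll}
m_1,m_2,m_3,m_4\ \hbox{ on } C_{e_0},\quad & m_1,m_3,m_2,m_4\ \hbox{ on the other circles at } v,\\[2pt]
n_1,n_2,n_4,n_3\ \hbox{ on } C_f, & n_1,n_3,n_4,n_2\ \hbox{ on the other circles at } w.
\end{array}$$
The first row uses the directions determined by $v$, and the second those determined by $w$. Cross-glue $m_i$ and $n_i$ by $\psi^+$ for $i=1,3$ and by $\psi^-$ for $i=2,4$. Do this for every $f$, and call the resulting oriented manifold $M$.

The maps $\psi^\pm$ take the edges at $v$ other than $e_0$ to the edges at $w$ other than $f$. By the right-hand column, the corresponding reconnections form neutral pairs. So in counting circles we need only consider, for each $f$, the four reconnections between $C_{e_0}$ and $C_f$ described by the left-hand column.

Let $a_i$ be the arc of $C_{e_0}$ from $m_i$ to $m_{i+1}$, for $i=1,2,3$. Let $b_1,b_2,b_3,b_4$ be the arcs of $C_f$ from $n_1$ to $n_2$, from $n_2$ to $n_4$, from $n_4$ to $n_3$, and from $n_3$ to $n_1$. After the reconnections, the strand which arrives at $m_1$ along $C_{e_0}$ traverses
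$$b_1,\quad a_1^{-1},\quad b_4^{-1},\quad a_2^{-1},\quad b_2,\quad a_3^{-1},\quad b_3^{-1}$$
and then leaves $m_4$ along $C_{e_0}$. Thus the whole of $C_f$ is spliced into $C_{e_0}$. Different edges $f$ use disjoint arcs of $C_{e_0}$, so a single circle results. That is, all of the annuli join up to form one torus.

The gluing maps are isometries between totally geodesic boundary components, so $M$ is hyperbolic and has finite volume. In each annular cusp take the horospherical cross section whose core has a fixed small length. These cross sections match under any isometry of the boundary, so they form a horospherical torus and $M$ is complete. Finally, every block used contains an annulus of this torus, so $M$ is connected. Hence $M$ is the required one-cusped manifold.
\end{proof}

\end{document}
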